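\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Dd}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\pd}{\partial}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Energy-critical ZK below the ground state]{On the energy-critical Zakharov-Kuznetsov equation below the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q53. Secondary: 35B40, 35B53}

\begin{abstract}
The focusing quintic Zakharov-Kuznetsov equation
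$$\pd_t u+\pd_x\Delta u+\pd_x u^5=0$$
on $\R^3$ is studied in its critical space $\dot H^1$. We prove that a solution exists globally and scatters whenever its energy and the norm of its gradient are smaller than those of the stationary solution $W$. The threshold is sharp, and the data need neither symmetry nor finite mass. The proof uses the concentration compactness method of Kenig and Merle. A Liouville theorem in a half-space forces a minimal nonscattering solution to travel and to have finite mass. Such a solution is then excluded by a virial estimate in the transversal variables, with a convex weight fitted to its trajectory.
\end{abstract}

\keywords{Zakharov-Kuznetsov equation -- energy-critical -- ground state -- large data scattering}

\maketitle
\tableofcontents

\section{Introduction}

Zakharov and Kuznetsov \cite{ZK74} proposed the case $n=3$, $k=1$ of
\begin{equation}\label{gZK}
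\pd_t u+\pd_x\Delta u+\pd_x u^{k+1}=0,\qquad (x,y)\in\R\times\R^{n-1},
\end{equation}
to describe ion sound waves travelling along a strong magnetic field. A rigorous derivation is given in \cite{LLS}. For $n=1$, \eqref{gZK} is the generalized Korteweg-de Vries equation (gKdV). The scaling of \eqref{gZK} preserves the norm of $\dot H^{s_c}$, where $s_c=\frac n2-\frac2k$. In dimensions $n\ge2$ the following is known at this regularity, for either sign of the nonlinearity.
\begin{itemize}
\item For $n\in\{2,3\}$ and $k\ge3$, Gr\"unrock \cite{G15} proved local well-posedness, and global well-posedness for small data, in $\dot H^{s_c}$ and in the corresponding Besov spaces.
\item Kinoshita \cite{Kin} obtained small data global well-posedness for $k=2$ and $n\ge3$.
\item Herr and Kinoshita \cite{HK} proved small data scattering for $k=1$ and $n\ge5$.
\end{itemize}
Much less is known about large solutions. For $n=2$, Farah, Linares, and Pastor \cite{FLP} derived global existence in $H^1$ below the ground state from the conservation laws, which leaves the asymptotic behaviour open. Large data scattering has been proved for defocusing equations in one dimension \cite{Dod}, \cite{FLPV}, \cite{CLS}, by means of Tao's monotonicity formula \cite{Tao}. We know of no such result in the literature for \eqref{gZK} with $n\ge2$.

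This paper treats the energy-critical case $n=3$, $k=4$ with the focusing sign,
\begin{equation}\label{ZK}
\pd_t u+\pd_x\Delta u+\pd_x u^5=0,\qquad u(0)=u_0\in\dot H^1(\R^3).
\end{equation}
Here even global existence does not follow from the conservation of the energy
$$E(u)=\frac12\int|\nabla u|^2-\frac16\int u^6,$$
because the lifespan in \cite{G15} depends on the profile of the data. The function $W(z)=(1+|z|^2/3)^{-1/2}$ solves $\Delta W+W^5=0$, so it is a stationary solution of \eqref{ZK}. We show that it marks the exact threshold for scattering.

\medskip

{\bf Main result:} \emph{Let $u_0\in\dot H^1(\R^3)$ with $E(u_0)<E(W)$. Then the solution of \eqref{ZK} is global and scatters if and only if $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$.}

\medskip

The full statement is Theorem \ref{main} in Section 2. For the Schr\"odinger equation, scattering below $W$ was proved by Kenig and Merle \cite{KM} for radial data. Without symmetry it is due to Killip and Visan \cite{KV} for $n\ge5$, to Dodson \cite{Dod4} for $n=4$, and recently to Su and Zhao \cite{SZ} for $n=3$. As in these works, a failure of the result produces a solution that stays in a compact set up to a translation $z(t)=(x(t),y(t))$ and a dilation $N(t)$. Two obstacles stand in the way of excluding it.

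The first is that $N(t)$ may be unbounded and the mass may be infinite. The interaction Morawetz estimates of \cite{Dod4} and \cite{SZ} use that the mass current is itself a conserved density, which is false for \eqref{ZK}. Tao's formula is not available either, since the longitudinal speed $3\xi^2+|\eta|^2$ of a wave is not a monotone function of $\xi^2+|\eta|^2$. We use instead that below the ground state mass flows only towards negative $x$. In Section 5 we prove a Liouville theorem: a compact solution cannot have spent its entire past to the left of a plane. It follows that $x(t)$ decreases at a definite speed. The solution then outruns all waves of low frequency, and this gives finite mass and $N(t)\sim1$ in Section 6.

The second obstacle is the transversal position $y(t)$. There is no Galilean invariance, and the formally conserved momentum $\int\pd_x^{-1}u\,\nabla_yu$ is not defined on $H^1$. We make no attempt to control $y(t)$. In Section 7 we construct, for an arbitrary path of length $O(T)$ in the plane, a convex weight with gradient $O(\sqrt T)$ whose Hessian is bounded and stays away from zero along the path. Truncating $\pd_x^{-1}$ costs a further factor $o(\sqrt T)$. The virial estimate then reads $T=o(T)$.

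Several ingredients come from earlier work. The linear estimates in Section 3.1 follow \cite{KPV93}, \cite{RV}, \cite{G14}, and \cite{G15}. Section 4 adapts the reductions of \cite{KM} and \cite{KV}. The recurrences over dyadic frequencies are modelled on \cite[Section 6]{KV}, see also \cite{SZ}, and a directional coercivity like \eqref{gap} is used in \cite{SZ}. The monotonicity of the localized mass goes back to Kato \cite{Kato}. It was turned into a tool for Liouville theorems by Martel and Merle \cite{MM}, and used with oblique planes for the Zakharov-Kuznetsov equation in \cite{CMPS}. The transversal virial functional is familiar from the Kadomtsev-Petviashvili equation \cite{Saut}. Our weight was suggested by the covering theorem of Alberti, Cs\"ornyei, and Preiss \cite{ACP} and by Serre's use of Brenier maps for conservation laws \cite{Serre}. Its construction is a semi-discrete form of the barycentric transport problem of Gozlan and Juillet \cite{GJ}.

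\section{Function spaces and precise statement of the result}

We write $z=(x,y)\in\R\times\R^2$ for points and $\zeta=(\xi,\eta)$ for frequencies. Solutions are real valued. We denote by $\|\cdot\|_p$ the norm of $L^p(\R^3)$ and by $\lb\cdot,\cdot\rb$ the $L^2$ pairing. Moreover $\dot H^1=\{f\in L^6:\nabla f\in L^2\}$, $\lb x\rb=(1+|x|^2)^{1/2}$, and $x_\pm=\max(\pm x,0)$. The free group $U(t)=e^{-t\pd_x\Delta}$ has the symbol $e^{it\xi|\zeta|^2}$.

Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The letters $K$, $N$, and $d$ always stand for numbers in $2^\Z$. We set
$$P_{\le K}=\chi(|D|/K),\quad P_K=P_{\le K}-P_{\le K/2},\quad P_{>K}=1-P_{\le K},\quad \Pi_R=\chi(RD_x),$$
and $\|f\|_B=\sup_KK^{-1/2}\|P_Kf\|_\infty$. By Bernstein's inequality, $\|f\|_B\ls\|\nabla f\|_2$.

For functions on $I\times\R^3$, where $I$ is a time interval, we use the norms
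\begin{align*}
\|u\|_{S(I)}&=\|u\|_{L^{16/3}_xL^{16}_{yt}},& \|u\|_{Y(I)}&=\|\nabla u\|_{L^4_{xyt}}+\|u\|_{S(I)},\\
\|F\|_{\Nn(I)}&=\|F\|_{L^1_xL^2_{yt}},& \|u\|_{X(I)}&=\|\nabla u\|_{L^\infty_tL^2_{xy}}+\|u\|_{Y(I)}.
\end{align*}
If $I_j\subset I$ are disjoint intervals, Minkowski's inequality gives
\begin{equation}\label{divide}
\sum_j\|u\|_{Y(I_j)}^{16}\ls\|u\|_{Y(I)}^{16},\qquad \sum_j\|F\|_{\Nn(I_j)}^2\le\|F\|_{\Nn(I)}^2.
\end{equation}
Let $\Dd_{t_0}F(t)=\int_{t_0}^tU(t-s)\pd_xF(s)\,ds$. A \emph{solution} on $I$ is a function $u\in C(I,\dot H^1)$ that lies in $Y(J)$ for all compact $J\subset I$ and satisfies $u(t)=U(t-t_0)u(t_0)-\Dd_{t_0}u^5(t)$ for $t,t_0\in I$. It \emph{scatters} at $\pm\infty$ if $U(-t)u(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.

By \emph{symmetries} we mean the maps
$$\tau_{N,z_0}f=N^{1/2}f(N(\cdot-z_0)),\qquad N\in2^\Z,\ z_0\in\R^3.$$
Combined with the time change $t\mapsto N^3t$, they map solutions to solutions and preserve $E$ and the $X$- and $Y$-norms.

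\begin{theorem}\label{main}
Let $u_0\in\dot H^1$ with $E(u_0)<E(W)$, and let $u$ be the maximal solution of \eqref{ZK}.
\begin{enumerate}
\item If $\|\nabla u_0\|_2<\|\nabla W\|_2$, then $u$ is global, $\|u\|_{X(\R)}\le C(E(u_0))$, and there are $u_\pm\in\dot H^1$ with
$$\lim_{t\to\pm\infty}\|u(t)-U(t)u_\pm\|_{\dot H^1}=0.$$
The map $u_0\mapsto u\in X(\R)$ is locally Lipschitz continuous. If also $u_0\in H^m$ for an integer $m\ge1$, then $u\in C(\R,H^m)$ and the convergence holds in $H^m$.
\item If $\|\nabla u_0\|_2\ge\|\nabla W\|_2$, then $u$ scatters in neither time direction.
\end{enumerate}
\end{theorem}

\section{Linear estimates and local theory}

\subsection{Strichartz and smoothing estimates}

\begin{lemma}\label{linear}
For every $t_0\in[-\infty,\infty]$ we have
\begin{gather}
\|Uf\|_{L^4_{xyt}}+\||\nabla|Uf\|_{L^\infty_xL^2_{yt}}\ls\|f\|_2,\qquad \|Uf\|_X+\|Uf\|_{L^4_xL^{20}_{yt}}\ls\|\nabla f\|_2,\label{hom}\\
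\|\Dd_{t_0}F\|_{L^\infty_tL^2_{xy}\cap L^4_{xyt}}\ls\|F\|_\Nn,\qquad \|\Dd_{t_0}F\|_X\ls\|\nabla F\|_\Nn,\label{inhom}\\
\|v\|_{L^{12}_{xyt}}\ls\|v\|_X,\qquad \|Uf\|_S\ls\|\nabla f\|_2^{3/4}\sup_t\|U(t)f\|_B^{1/4}.\label{refined}
\end{gather}
\end{lemma}

\begin{proof}
Let $\tilde f(\xi,y)$ be the Fourier transform of $f$ in $x$. Up to a unimodular factor, the transform of $Uf$ is a free Schr\"odinger wave in $y\in\R^2$ at time $t\xi$. By the Strichartz estimate in two dimensions, its $L^4_{yt}$-norm is $\ls|\xi|^{-1/4}\|\tilde f(\xi)\|_{L^2_y}$. The embedding $\dot H^{1/4}(\R)\subset L^4(\R)$ and Minkowski's inequality give the $L^4$-estimate. Substituting $\xi|\zeta|^2$ for $\xi$ and using Plancherel's theorem in $(y,t)$, we find for every $x$
$$\||\nabla|Uf(x)\|_{L^2_{yt}}^2=c\int\frac{|\zeta|^2}{3\xi^2+|\eta|^2}|\hat f|^2d\zeta.$$
Now let $(p,q)=(\frac{16}3,16)$ or $(4,20)$, and $\gamma=\frac14-\frac1q$. Fractional integration in $y$, $t$, and $x$ yields
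$$\|Uf\|_{L^p_xL^q_{yt}}\ls\big\||D_x|^{\frac14-\frac1p}|D_y|^{2\gamma}|D_t|^\gamma Uf\big\|_{L^4_{xyt}}.$$
On free solutions $|D_t|$ has the symbol $|\xi||\zeta|^2$. Since $\frac14-\frac1p+5\gamma=1$, the whole multiplier is at most $|\zeta|$. This proves \eqref{hom}.

For \eqref{inhom} we may take $t_0=-\infty$, because changing $t_0$ adds a free solution. By the dual of the smoothing estimate and \eqref{divide}, the $L^2$-valued function $U(-t)\Dd_{t_0}F(t)$ is continuous, vanishes at $-\infty$, and has $2$-variation $\ls\|F\|_\Nn$. The embedding $V^2_{-,rc}\subset U^4$ \cite[Corollary 2.6]{HHK} writes it as $\sum\lambda_ja_j$, where $\sum|\lambda_j|\ls\|F\|_\Nn$ and each $a_j$ is a step function whose values $\psi_i$ satisfy $\sum\|\psi_i\|_2^4=1$. All exponents in $L^4_{xyt}$ and $S$ are at least $4$, so \eqref{hom} extends to such step functions. Applying this to $F$ and $\nabla F$ gives \eqref{inhom}.

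Finally, let $m$ be the maximal function of $|\nabla v(t)|$. Then
$$|v|\ls\sum_K\min(K^{1/2}\|v(t)\|_B,K^{-1}m)\ls\|v(t)\|_B^{2/3}m^{1/3},$$
so $\|v\|_{L^{12}}^3\ls\sup_t\|v(t)\|_B^2\|\nabla v\|_{L^4}$. Together with $\|v\|_S\le\|v\|_{L^4_xL^{20}_{yt}}^{5/8}\|v\|_{L^{12}}^{3/8}$ this proves \eqref{refined}.
\end{proof}

\subsection{The kernel of the propagator}

Let $G_K(s,z)$ be the convolution kernel of $\pd_xP_KU(s)$.

\begin{lemma}\label{kernel}
For all $K$ and all $R>0$ we have
\begin{equation}\label{K1}
\|G_K(s)\|_\infty\ls K^4\lb K^3s\rb^{-4/3},\qquad \int_\R\|\Pi_RG_K(s)\|_\infty\,ds\ls R^{-1}.
\end{equation}
There is a constant $C_*$ such that, for every $m$,
\begin{equation}\label{K2}
|G_K(s,z)|\ls_mK^4(1+K|z|+K^3|s|)^{-m}
\end{equation}
if $|z|\ge C_*K^2|s|$, and also if $s\ge0$ and $x\ge-K^2s/8$.
\end{lemma}

\begin{proof}
By scaling we take $K=1$. Then $G_1$ is bounded. Integrating in $\eta$, we see that $G_1(s)$ is $P_1$ applied to
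$$\frac cs\int\chi(\xi/2)e^{i\Phi(\xi)}d\xi,\qquad \Phi(\xi)=x\xi+s\xi^3-\frac{|y|^2}{4s\xi}.$$
On both half-lines $|\Phi'''|=6|s|+\frac{3|y|^2}{2|s|\xi^4}\ge6|s|$, so van der Corput's lemma gives the first bound. This implies the second one for $R\ls1$.

For large $R$ we decompose dyadically into $|\xi|\sim\lambda\ls1/R$ and replace $\xi$ by $\lambda\xi$. The amplitude is then $\lambda^2$ times a uniformly smooth function supported in $|\xi|\sim|\eta|\sim1$. Up to linear terms the phase is $\lambda s(\xi|\eta|^2+\lambda^2\xi^3)$. The bracket has the Hessian determinant $8\xi(3\lambda^2\xi^2-|\eta|^2)$, which stays away from zero. Stationary phase \cite[Chapter VIII]{Stein} bounds each piece by $\lambda^2\lb\lambda s\rb^{-3/2}$. We integrate in $s$ and sum over $\lambda$.

In the two regions of \eqref{K2}, the gradient of $z\cdot\zeta+s\xi|\zeta|^2$ has size $\gs|z|+|s|$ for $\frac12\le|\zeta|\le2$. In the second region this holds because $3\xi^2+|\eta|^2\ge\frac14$. Repeated integration by parts gives \eqref{K2}.
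\end{proof}

By \eqref{K1}, interpolation, and density,
\begin{equation}\label{L6}
\lim_{|t|\to\infty}\|U(t)f\|_6=0\qquad\text{for all }f\in\dot H^1.
\end{equation}

\subsection{Local theory and stability}

H\"older's inequality gives
\begin{equation}\label{holder}
\|v_0v_1v_2v_3v_4\|_\Nn\le\|v_0\|_{L^4_{xyt}}\prod_{j=1}^4\|v_j\|_S,
\end{equation}
and hence $\|\nabla(u^5-v^5)\|_\Nn\ls(\|u\|_Y+\|v\|_Y)^4\|u-v\|_Y$.

\begin{prop}\label{local}
\begin{enumerate}
\item If $\|U\phi\|_{Y(I)}$ is small and $t_0$ is a point or a possibly infinite endpoint of $I$, then $u=U\phi-\Dd_{t_0}u^5$ has a unique solution with $\|u\|_{Y(I)}\le2\|U\phi\|_{Y(I)}$. Every datum in $\dot H^1$ has a unique maximal solution. If its $Y$-norm is finite up to one end of its lifespan, that end is infinite and the solution scatters there.
\item Let $\tilde u\in C(I,\dot H^1)$ solve $\pd_t\tilde u+\pd_x\Delta\tilde u+\pd_x\tilde u^5=\pd_xe$ with $\|\tilde u\|_{Y(I)}\le L$. If
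$$\|u_0-\tilde u(t_0)\|_{\dot H^1}+\|\nabla e\|_{\Nn(I)}=\e\le\e_0(L),$$
then the solution with $u(t_0)=u_0$ exists on $I$, and $\|u-\tilde u\|_{X(I)}\le C(L)\e$.
\item If $u$ is a solution with $\|u\|_{Y(I)}<\infty$ and $u(t_0)\in H^m$, then $u\in C(I,H^m)$, and $u$ scatters in $H^m$ at infinite ends of $I$. On compact intervals every solution is a limit in $X$ of $H^4$-solutions, and also in $C(I,L^2)$ if $u(t_0)\in L^2$. The energy is conserved, and so is the mass $\|u\|_2^2$ if it is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the contraction principle in $Y$, based on Lemma \ref{linear} and \eqref{holder}. For (2), use \eqref{divide} to split $I$ into $O(1+L^{16})$ intervals on which $\tilde u$ is small in $Y$. On each of them in turn, apply the same estimates to $u-\tilde u$.

For (3), let $\|u\|_{(j)}$ be the norm of $\nabla^ju$ in $L^\infty_tL^2_{xy}\cap L^4_{xyt}$, plus $\|\nabla^{j-1}u\|_S$ if $j\ge1$. In each term of $\nabla^ju^5$ we place a factor of highest order in $L^4$. Then \eqref{holder} bounds $\|\nabla^ju^5\|_\Nn$ by $C_j\|u\|_Y^4\|u\|_{(j)}$ plus a polynomial in $\|u\|_{(1)},\dots,\|u\|_{(j-1)}$. Thus on intervals where the $Y$-norm is small, the Picard iterates are bounded in $\|\cdot\|_{(j)}$ for $j\le m$. It follows that $\nabla^ju^5\in\Nn(I)$ for $j\le m$, which gives continuity and scattering in $H^m$. The approximation follows from (2) and from the case $j=0$ of the estimate, applied to differences. The conservation laws hold for $H^4$-solutions and pass to the limit.
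\end{proof}

\section{Minimal nonscattering solutions}

\subsection{Variational estimates}

The sharp Sobolev inequality \cite{Aubin}, \cite{Talenti} reads
\begin{equation}\label{sobolev}
\|f\|_6^6\le\|\nabla W\|_2^{-4}\|\nabla f\|_2^6,\qquad\text{where }\|\nabla W\|_2^2=3E(W).
\end{equation}
Consequently
\begin{equation}\label{trap}
\|\nabla f\|_2\le\|\nabla W\|_2\qquad\text{implies}\qquad\tfrac13\|\nabla f\|_2^2\le E(f)\le\tfrac12\|\nabla f\|_2^2.
\end{equation}
A solution of energy less than $E(W)$ therefore never satisfies $\|\nabla u(t)\|_2=\|\nabla W\|_2$. Hence the set
$$\Rr=\{f\in\dot H^1:E(f)<E(W),\ \|\nabla f\|_2<\|\nabla W\|_2\}$$
is invariant under the flow. In case (2) of Theorem \ref{main} we get $\|u(t)\|_6^6=3\|\nabla u(t)\|_2^2-6E(u)>3E(W)$ for all $t$. By \eqref{L6}, this proves that part of the theorem.

\begin{lemma}
For $f\in\Rr$ and every unit vector $e\in\R^3$,
\begin{equation}\label{gap}
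\|\pd_ef\|_2^2-\frac13\|f\|_6^6\ge\Big(1-\frac{E(f)^2}{E(W)^2}\Big)\|\pd_ef\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
Complete $e$ to an orthonormal frame. Applying \eqref{sobolev} after a volume preserving dilation of the three axes gives $\|f\|_6^6\le3E(W)^{-2}\prod_j\|\pd_jf\|_2^2$. Write $\alpha=\|\pd_ef\|_2^2$ and $\|\nabla f\|_2^2=\alpha+2bE(W)$. Then $\frac13\|f\|_6^6\le\alpha b^2$, and so
$$2E(f)\ge2bE(W)+\alpha(1-b^2).$$
Suppose that $b\ge1$. Since $\alpha\le(3-2b)E(W)$, the right hand side is at least $(2+(b-1)^2(2b+1))E(W)$, which is impossible. Thus $b<1$, and then the same inequality gives $b\le E(f)/E(W)$.
\end{proof}

\subsection{Compactness}

Let $E_c$ be the supremum of all $E<E(W)$ for which the solutions with values in $\Rr$ and energy at most $E$ are bounded in $Y$, uniformly on all compact intervals. By Proposition \ref{local}, $E_c>0$, and it remains to prove that $E_c=E(W)$. \emph{From now on we assume $E_c<E(W)$.}

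\begin{lemma}\label{PS}
Let $u_n$ be solutions on compact intervals $I_n\ni0$ with $f_n=u_n(0)\in\Rr$ and $\limsup E(f_n)\le E_c$. Suppose that the $Y$-norms of $u_n$ on $I_n\cap(-\infty,0]$ and on $I_n\cap[0,\infty)$ both tend to infinity. Then, after applying symmetries, a subsequence of $(f_n)$ converges in $\dot H^1$.
\end{lemma}

\begin{proof}
We pass to subsequences without comment. If $\|Uf_n\|_S\to0$, then \eqref{holder} and Proposition \ref{local}(2) with $\tilde u=Uf_n$ bound $u_n$ in $Y$, a contradiction. So by \eqref{refined}, after applying symmetries, $|P_1U(t_n)f_n(0)|\gs1$ for suitable $t_n$. Hence $U(t_n)f_n\rightharpoonup\phi\ne0$ in $\dot H^1$. Absorbing a finite limit of $t_n$ into $\phi$, we may assume that $t_n\equiv0$ or $t_n\to\pm\infty$. For $r_n=f_n-U(-t_n)\phi$ we have
\begin{align*}
\|\nabla f_n\|_2^2&=\|\nabla\phi\|_2^2+\|\nabla r_n\|_2^2+o(1),\\
E(f_n)&=E(U(-t_n)\phi)+E(r_n)+o(1).
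\end{align*}
The second line uses the Brezis-Lieb lemma if $t_n\equiv0$, and \eqref{L6} otherwise.

Suppose that $r_n\to0$. If $t_n\to\pm\infty$, the $Y$-norm of $Uf_n$ on one half-line tends to zero, contrary to the hypothesis. So $t_n\equiv0$, and the lemma follows.

It remains to exclude $\|\nabla r_n\|_2\gs1$. Proposition \ref{local}(1) provides a solution $v$ with $v(-t_n)-U(-t_n)\phi\to0$. Let $w_n$ be the solution with $w_n(-t_n)=r_n$. By \eqref{trap} and the two identities above, $v$ and $w_n$ take values in $\Rr$ for large $n$, and their energies stay below a number less than $E_c$. So they are global and bounded in $X(\R)$. We claim that
\begin{equation}\label{locconv}
w_n\to0\quad\text{and}\quad\nabla w_n\to0\qquad\text{in }L^2_{loc}(\R^4).
\end{equation}

Since $\pd_tw_n$ is bounded in $L^\infty_t\dot H^{-2}$, we may assume that $w_n(t)\rightharpoonup w(t)$ in $\dot H^1$ for every $t$. Then $w\in Y(\R)$, and $w_n(t)^5\rightharpoonup w(t)^5$ in $L^{6/5}$. For $\hat h\in C_c^\infty(\R^3\setminus\{0\})$,
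$$\lb\nabla w_n(t),\nabla U(t)h\rb=\lb\nabla U(t_n)r_n,\nabla h\rb+\int_{-t_n}^t\lb\nabla w_n^5,\nabla\pd_xU(s)h\rb\,ds.$$
The first term on the right tends to zero. By \eqref{refined}, $w_n$ is bounded in $L^{24}_tL^8_{xy}$, so $\nabla w_n^5$ is bounded in $L^6_tL^1_{xy}$. By \eqref{K1}, $\nabla\pd_xUh\in L^{6/5}_tL^\infty_{xy}$. Large $|s|$ thus contribute uniformly little, and we can pass to the limit. We obtain $w=-\Dd_{t_*}w^5$ with $t_*=-\lim t_n$. Hence $\|w\|_{Y(J)}\ls\|w\|_{Y(J)}^5$ for all intervals $J$ ending at $t_*$, and $w=0$ by continuity in $J$.

This gives the first half of \eqref{locconv}, and also $\nabla P_{\le K}w_n\to0$ in $L^2_{loc}$ for each $K$. For the high frequencies, split $\R$ into $O(\e^{-2})$ intervals on which $\|\nabla w_n^5\|_\Nn\le\e$. On each of them $w_n$ is within $O(\e)$ of a free solution in $L^\infty_t\dot H^1$. By the smoothing estimate, the $L^2$-norm of $\nabla P_{>K}w_n$ on a fixed compact set is $\ls\e+\e^{-1}K^{-1}$. So \eqref{locconv} holds.

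Every term of $\nabla((v+w_n)^5-v^5-w_n^5)$ is the product of $v\nabla w_n$ or $w_n\nabla v$ with three factors that are bounded in $S$. The two products tend to zero in $L^{16/7}_xL^{16/5}_{yt}$. To see this, approximate $v$ in $S$ and $\nabla v$ in $L^4$ by bounded functions of compact support, and note that \eqref{locconv} also holds in $L^{16/5}_{loc}$ by interpolation. Proposition \ref{local}(2) with $\tilde u=v+w_n$ now bounds $u_n(\cdot+t_n)$ in $Y$, a contradiction.
\end{proof}

Let $\Aa$ be the set of $f\in\Rr$ with $E(f)\le E_c$ whose maximal solution has infinite $Y$-norm in both time directions. Solutions with data in $\Aa$ are called \emph{critical}. The set $\Aa$ is invariant under the flow and the symmetries, does not contain $0$, and is closed by stability.

By the definition of $E_c$ there are solutions of energy at most $E_c+1/n$ and $Y$-norm at least $n$. We choose their time origins so that both halves have norm at least $n/2$. Then Lemma \ref{PS} and stability show that $\Aa$ is nonempty. The same lemma shows that $\Aa$ is compact modulo symmetries, so $\|f\|_B\ge2c_0>0$ on $\Aa$. Put
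$$\Cc=\{f\in\Aa:|P_1f(0)|\ge c_0\}.$$
A sequence of symmetries without a convergent subsequence tends weakly to zero. Therefore $\Cc$ is compact, and
\begin{equation}\label{proper}
\begin{gathered}
\text{if $g_n\in\Cc$ and $\tau_{N_n,z_n}g_n$ has a nonzero limit in $\dot H^1$,}\\
\text{then a subsequence of $(N_n,z_n,g_n)$ converges in $2^\Z\times\R^3\times\Cc$.}
\end{gathered}
\end{equation}
At every time, a critical solution has a \emph{representation}
$$u(t)=\tau_{N(t),z(t)}g(t),\qquad g(t)\in\Cc,\quad z(t)=(x(t),y(t)).$$
Taking the first admissible pair in an enumeration of $2^\Z\times\mathbb Q^3$ makes $N$ and $z$ Borel functions. Implicit constants may depend on $\Cc$ from now on.

\begin{prop}\label{critical}
All critical solutions are global. If $|t'-t|\le TN(t)^{-3}$, then, for any choice of representations,
\begin{equation}\label{const}
N(t')\sim_TN(t),\qquad|z(t')-z(t)|\ls_TN(t)^{-1},
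\end{equation}
and the $Y$-norm of $u$ between $t$ and $t'$ is $\ls_T1$. There is a critical solution with $N(t)\ge1$ for all $t\in\R$.
\end{prop}

\begin{proof}
The data in $\Cc$ have a common time of existence. If the lifespan had a finite end $T_*$, it would follow that $N(t)\to\infty$ and $u(t)\rightharpoonup0$ as $t\to T_*$. Then $P_{\le K}u=-P_{\le K}\Dd_{T_*}u^5$. Since $u^5$ is bounded in $L^{6/5}$, Bernstein's inequality gives
$$\|u(t)\|_2\ls K^2|T_*-t|+K^{-1}\qquad\text{for all }K.$$
So the mass is finite and tends to zero, contradicting its conservation.

By stability, the solutions with data in $\Cc$ are bounded in $Y([-T,T])$, and their values on $[-T,T]$ form a compact subset of $\dot H^1\setminus\{0\}$. Now \eqref{proper} and scaling give \eqref{const}.

Let $u$ be critical and $n\ge1$. We claim that there is a time $t_n$ with $N(t)\ge N(t_n)$ for $|t-t_n|\le nN(t_n)^{-3}$. Otherwise there is a sequence with $N(s_{j+1})\le N(s_j)/2$ and $|s_{j+1}-s_j|\le nN(s_j)^{-3}$. Then $|s_j-s_0|\le nN(s_j)^{-3}$, and \eqref{const} gives $N(s_0)\ls_nN(s_j)\to0$, which is absurd.

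A subsequence of $g(t_n)$ converges in $\Cc$. By stability and \eqref{proper}, the solution starting from the limit has, at every time, a representation with $N\ge1$. By \eqref{const} its Borel representation satisfies $N\gs1$, and we rescale.
\end{proof}

\subsection{Duhamel's formula and the source term}

Put
$$f_K=u^5-(P_{\le K/32}u)^5.$$
The subtracted term has frequencies less than $K/2$, so $P_Kf_K=P_Ku^5$. For a measurable set $\Omega\subset\R^3$ and a fixed time we write
\begin{align*}
a_K(\Omega)&=K\|P_Ku\|_{L^2(\Omega)},&\tilde a_K(\Omega)&=\sup_{K'\ge K/16}(K/K')^{1/20}a_{K'}(\Omega),\\
b_K(\Omega)&=K^{-1/2}\|P_Ku\|_{L^\infty(\Omega)},&\tilde b_K(\Omega)&=\sup_{K'}\min(K/K',K'/K)^{2/5}b_{K'}(\Omega).
\end{align*}
All four quantities are $\ls1$.

\begin{lemma}
For a critical solution $u$ we have
\begin{equation}\label{source}
\|f_K\|_{L^1(\Omega)}\ls K^{-1/2}\,\tilde a_K(\Omega)\,\tilde b_K(\Omega)\ls K^{-1/2}
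\end{equation}
at every time. Moreover, with absolutely convergent integrals,
\begin{equation}\label{duhamel}
P_Ku(t)=-\int_0^\infty G_K(s)*f_K(t-s)\,ds=\int_0^\infty G_K(-s)*f_K(t+s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=P_{\le K/32}u$ and $w=u-v$, so that $|f_K|\ls|w|^5+|w|v^4$. With all norms taken over $\Omega$,
$$\|wv^4\|_1\le\|w\|_2\|v\|_6^3\|v\|_\infty\ls K^{-1}\tilde a_K\cdot K^{1/2}\tilde b_K.$$
For $K'\ge K/16$ we have
$$\|P_{K'}u\|_5^5\le K'^{-1/2}a_{K'}^2b_{K'}^3\ls K^{-1/2}(K/K')^{1/20}\tilde a_K\tilde b_K.$$
Summing the fifth roots proves \eqref{source}.

By \eqref{K1} the integrals in \eqref{duhamel} converge. It remains to see that $U(-s)u(s)\rightharpoonup0$ as $|s|\to\infty$. For $g\in C_c^\infty$, $h\in\dot H^1$, and any symmetry $\tau$,
$$|\lb\nabla\tau g,\nabla U(s)h\rb|\le\|\Delta g\|_{6/5}\|U(s)h\|_6.$$
So the claim follows from \eqref{L6} and the compactness of $\Cc$.
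\end{proof}

\section{A Liouville theorem in a half-space}

\subsection{Statement and preparations}

\begin{theorem}\label{liouville}
There is a number $A\ge1$ such that no critical solution has representations with
\begin{equation}\label{barrier}
x(t)+\frac A{N(t)}\le0\qquad\text{for all }t\le0.
\end{equation}
\end{theorem}

No upper or lower bound on $N(t)$ is assumed. For the proof, suppose that $u$ satisfies \eqref{barrier} with a large $A$. Implicit constants will not depend on $A$, and all times will be nonpositive. We write $H_\lambda=\{x\ge\lambda\}$ and
$$Q_d(t,y)=[t-d^3,t]\times\{z':|z'-(0,y)|\le d\}.$$
The quantity
$$\Mm^2=\sup_{d,t,y}\,d^{-3}\iint_{Q_d(t,y)}\big(|\nabla u|^2+d^{-2}u^2\big)$$
is finite by the Sobolev inequality. We shall prove that $\Mm=0$, which forces $u=0$. The idea is that Duhamel's formula bounds the solution in $H_0$ by a small multiple of $\Mm$, while the mass flux gives the reverse inequality. Both \eqref{barrier} and $\Mm$ are invariant under dyadic scaling and translation in $y$.

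The small parameter is
$$\delta=\sup_{t,K}K\|\lb Kx_-\rb^{-1}P_Ku(t)\|_2.$$
It tends to zero as $A\to\infty$, uniformly in $u$. Indeed, by the compactness of $\Cc$, the terms for which $K/N(t)$ is very small or very large are small. For each of the finitely many remaining ratios, $P_Ku(t)$ is concentrated within a distance $O(1/K)$ of $z(t)$, whereas $Kx(t)\ls-A$.

We also use Bernstein's inequality with weights. If $\varpi(x)=\lb x_+\rb^\alpha\lb x_-\rb^\beta$, then
\begin{equation}\label{bernstein}
\|\varpi(Kx)\nabla^jP_Kf\|_p\ls K^{j+\frac32-\frac3p}\|\varpi(Kx)P_Kf\|_2,\qquad 2\le p\le\infty,\ j=0,1.
\end{equation}
This holds because $P_Kf$ is reproduced by convolution with a Schwartz function at scale $1/K$. In particular $\tilde a_K(H_0)+\tilde b_K(H_0)\ls\delta$.

\subsection{The solution to the right of the plane}

We first need a rate of decay.

\begin{lemma}\label{rate}
If $A$ is large, then $b_K(H_\lambda)\ls\lb K\lambda\rb^{-2/5}$ for all $\lambda\ge0$.
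\end{lemma}

\begin{proof}
For $\Lambda\ge1$ let $\omega(r)=\min(1+r,\Lambda)^{2/5}$. The number $\beta=\sup_{t,K,\lambda}\omega(K\lambda)b_K(H_\lambda)$ is finite, and $\tilde b_K(H_\lambda)\le\beta/\omega(K\lambda)$. We evaluate the first formula in \eqref{duhamel} at $z\in H_\lambda$. By \eqref{K1} and \eqref{source}, the sources in $H_{\lambda/2}$ contribute at most $CK^{1/2}\delta\beta/\omega(K\lambda)$. For the other sources $z'$ we have $x-x'\ge\lambda/2$. So \eqref{K2} applies, and they contribute at most $CK^{1/2}\lb K\lambda\rb^{-1}$. Thus $\beta\ls\delta\beta+1$. We absorb the first term and let $\Lambda\to\infty$.
\end{proof}

\begin{lemma}\label{right}
Let $\varpi(x)=\lb x_+\rb^{1/8}\lb x_-\rb^{-17}$ and $a^*=\sup_{t,K}K\|\varpi(Kx)P_Ku(t)\|_2$. If $A$ is large, then $a^*\ls\delta^{1/4}\Mm$.
\end{lemma}

\begin{proof}
Let $a=\sup_{t,K}a_K(H_0)$. We shall show that, for all $\lambda\in\R$,
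\begin{equation}\label{halfspace}
\|P_1u(t)\|_{L^2(H_\lambda)}\ls\delta^{1/4}(a+\Mm)\lb\lambda_+\rb^{-1/4}\lb\lambda_-\rb^{16}.
\end{equation}
By scaling and dyadic summation in $\lambda$, this gives $a\le a^*\ls\delta^{1/4}(a+\Mm)$. Since $a$ is finite, the lemma follows.

Write $f=f_1$, $v=P_{\le1/32}u$, and $w=u-v$, so that $|f|\ls|w|(u^4+v^4)$. In the first formula of \eqref{duhamel} we split $f(t-s,z')$ according to the position of $x'$ relative to $0$ and to
$$\lambda_s=1+\frac{\lambda_+}2+\frac s{16}.$$

\emph{Case 1: $x'\ge\lambda_s$.} By Lemma \ref{rate} and interpolation with $L^2$,
$$\sum_K\|P_Ku\|_{L^{16}(H_{\lambda_s})}\ls\delta^{1/8}\sum_KK^{5/16}\lb K\lambda_s\rb^{-7/20}\ls\delta^{1/8}\lambda_s^{-5/16}.$$
Since $\|w\|_{L^2(H_0)}\ls a$, we get $\|f\|_{L^{4/3}(H_{\lambda_s})}\ls\delta^{1/2}a\lambda_s^{-5/4}$. Convolution with $G_1(s)$ maps $L^{4/3}$ to $L^2$ uniformly in $s$. Integration in $s$ gives the bound $\delta^{1/2}a\lb\lambda_+\rb^{-1/4}$.

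In the remaining cases $x\ge\lambda$ and $x'\le\lambda_s$, and we claim that
\begin{equation}\label{offdiag}
|G_1(s,z-z')|\ls\lb\lambda_-\rb^{11}(1+\lambda_++|z-z'|+s)^{-11}.
\end{equation}
We have $x-x'\ge\frac12\lambda_+-\lambda_--1-\frac s{16}$, so in particular $\lambda_+\ls1+|z-z'|+s$. If $s\ge16(1+\lambda_-)$ or $|z-z'|\ge C_*s$, then \eqref{K2} applies. Otherwise $1+|z-z'|+s\ls\lb\lambda_-\rb$, and \eqref{offdiag} holds because $G_1$ is bounded.

\emph{Case 2: $0\le x'<\lambda_s$.} By \eqref{source}, $\|f\|_{L^1(H_0)}\ls\delta a$. With \eqref{offdiag} and Young's inequality, the contribution is $\ls\delta a\lb\lambda_+\rb^{-1}\lb\lambda_-\rb^{11}$.

\emph{Case 3: $x'<0$.} Here $|x'|\le|z-z'|+\lambda_-$. By \eqref{offdiag}, the contribution is pointwise $\ls\lb\lambda_+\rb^{-1}\lb\lambda_-\rb^{16}J(z)$, where
$$J(z)=\int_0^\infty\int_{x'<0}(1+|z-z'|+s)^{-5}\lb x'\rb^{-5}|f(t-s,z')|\,dz'ds.$$
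For $K\ge1/16$ we have $\|\lb x_-\rb^{-1}P_Ku\|_2\ls\min(\delta,K^{-1})$. Therefore
$$\|J\|_1\ls\sup_t\|\lb x_-\rb^{-1}w\|_3\ls\sum_{K\ge1/16}\min(\delta,K^{-1})^{2/3}K^{1/6}\ls\delta^{1/2}.$$
On a ball $B$ of radius $d$, the H\"older and Sobolev inequalities and the bound on $\|u\|_6$ give
$$\int_B|u|^5\ls d^{1/2}\|u\|_{L^6(B)}^2\ls d^{1/2}\int_B\big(|\nabla u|^2+d^{-2}u^2\big).$$
Hence $\iint_{Q_d}|u|^5\ls d^{7/2}\Mm^2$. The weight in $J$ is $\ls(1+|z'-(0,y)|+s)^{-5}$. By Jensen's inequality, $|v|^5$ is dominated by the convolution of $|u|^5$ with a rapidly decreasing function, which this weight absorbs. Thus
$$\|J\|_\infty\ls\sum_{d\ge1}d^{-5}d^{7/2}\Mm^2\ls\Mm^2.$$
It follows that $\|J\|_2\ls\delta^{1/4}\Mm$, and \eqref{halfspace} is proved.
\end{proof}

\subsection{The mass flux}

\begin{lemma}\label{flux}
If $A$ is large, then $\Mm\ls a^*$.
\end{lemma}

\begin{proof}
By scaling and translation it suffices to estimate the integral over $Q_1(t,0)$. Put
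$$q(u)=3u_x^2+|\nabla_yu|^2-\tfrac53u^6,\qquad\sigma=1-E_c^2/E(W)^2,\qquad\theta=\sigma/8.$$
Adding \eqref{gap} over the coordinate directions with the coefficients $3,1,1$ gives
\begin{equation}\label{qpos}
\int q(u)\ge\sigma\|\nabla u\|_2^2.
\end{equation}
Let $\psi=\chi(x_+)(3+\theta\lb y\rb-x)^{-40}$, extended by zero to $x\ge2$. Integration by parts gives
$$-\frac d{dt}\int\psi u^2=\int\psi_x\,q(u)+2\int u_x\nabla_y\psi\cdot\nabla_yu-\int(\pd_x\Delta\psi)u^2$$
for $H^4$-solutions, and for $u$ by approximation. Define $\omega>0$ by
$$\omega^2=40(2+\theta\lb y\rb+|x-1|)^{-41}.$$
Then $|\nabla\omega|\ls\lb z\rb^{-1}\omega$. For $x\le1$ we have $\psi_x=\omega^2$ and $|\nabla_y\psi|\le\theta\omega^2$. Hence
\begin{equation}\label{kato}
-\frac d{dt}\int\psi u^2\ge\int\omega^2\big(q(u)-\theta|\nabla u|^2\big)-C\int\frac{u^2}{\lb z\rb^{40}}-C\int_{H_1}\frac{|\nabla u|^2+u^6}{\lb z\rb^{40}}.
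\end{equation}
We treat the three terms in turn.

\emph{The first term.} Given a small $\e$, compactness provides $\rho=\rho(\e)$ such that the ball $B$ with centre $z(t)$ and radius $\rho/N(t)$ satisfies
$$\int_{B^c}|\nabla u|^2\le\e\|\nabla u\|_2^2,\qquad\|u\|_{L^6(B^c)}^4\le\e.$$
By \eqref{barrier}, $|z(t)|\ge A/N(t)$. So for $A\gg\rho$ we have $\omega=(1+O(\rho/A))\,\omega(z(t))$ on $B$. With \eqref{qpos} this gives
$$\int_B\omega^2q(u)\ge\omega(z(t))^2(\sigma-3\e-C\rho/A)\|\nabla u\|_2^2\ge\frac\sigma2\int_B\omega^2|\nabla u|^2.$$
Outside of $B$, the Sobolev inequality yields
$$\int_{B^c}\omega^2u^6\le\e\|\omega u\|_6^2\ls\e\int\omega^2|\nabla u|^2+\e\int|\nabla\omega|^2u^2.$$
We fix $\e$ small and then take $A$ large. The first term in \eqref{kato} is then at least $\frac\sigma8\int\omega^2|\nabla u|^2-C\int\lb z\rb^{-40}u^2$.

\emph{The third term.} By \eqref{bernstein}, for $K\ge1$ and $K\le1$ respectively,
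\begin{align*}
\|\nabla P_Ku\|_{L^2(H_1)}+\|P_Ku\|_{L^6(H_1)}&\ls K^{-1/8}a^*,\\
\|\nabla P_Ku\|_{L^\infty(H_1)}+\|P_Ku\|_{L^\infty(H_1)}&\ls K^{1/2}a^*.
\end{align*}
Since $a^*\ls1$ by Lemma \ref{right}, the last integral in \eqref{kato} is $\ls(a^*)^2$.

\emph{The second term.} Again by \eqref{bernstein}, $|P_Ku|\ls K^{1/2}\lb Kx\rb^{17}a^*$. For $K\ge1$ we also have $\|\lb z\rb^{-20}P_Ku\|_2\ls K^{-1}\|\lb z\rb^{-20}\nabla u\|_2$. Splitting at a large frequency $\Lambda$, we obtain
$$\int_{t-2}^t\int\frac{u^2}{\lb z\rb^{40}}\le C_\Lambda(a^*)^2+C\Lambda^{-2}\int_{t-2}^t\int\frac{|\nabla u|^2}{\lb z\rb^{40}}\le C_\Lambda(a^*)^2+C\Lambda^{-2}\Mm^2.$$

Now integrate \eqref{kato} from $t_1$ to $t$ and average over $t_1\in[t-2,t-1]$. Since $0\le\psi\ls\lb z\rb^{-40}$, we find
$$\iint_{Q_1(t,0)}\big(|\nabla u|^2+u^2\big)\ls\int_{t-2}^t\int\frac{u^2}{\lb z\rb^{40}}+(a^*)^2.$$
Thus $\Mm^2\le C_\Lambda(a^*)^2+C\Lambda^{-2}\Mm^2$, and we choose $\Lambda$ large.
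\end{proof}

Lemmas \ref{right} and \ref{flux} give $\Mm\ls\delta^{1/4}\Mm$. For large $A$ this means $\Mm=0$, and Theorem \ref{liouville} is proved.

\subsection{Motion of the centre}

For the rest of the paper, $u$ is the critical solution with $N(t)\ge1$ from Proposition \ref{critical}.

\begin{kor}\label{motion}
There are constants $c_1,C_1>0$ such that
\begin{equation}\label{ballistic}
x(t)\le x(s)-c_1(t-s)+C_1\qquad\text{for all }s\le t.
\end{equation}
\end{kor}

\begin{proof}
Let $\Phi=x+A/N$. We claim that there is a number $T$ with the following property: for every $t$ there is $t'\in[t-TN(t)^{-3},t]$ with $\Phi(t')>\Phi(t)+1/N(t)$. Otherwise rescaling produces critical solutions $u_n$ with $u_n(0)\in\Cc$ that have representations with $\Phi\le A+1$ on $[-n,0]$. A subsequence of the data converges. By stability and \eqref{proper}, the limiting solution has a representation with $\Phi\le A+1$ at every negative time. After a translation in $x$, this contradicts Theorem \ref{liouville}.

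Iterating the claim, we get $t=t_0>t_1>\dots$ with $t_j-t_{j+1}\le TN(t_j)^{-3}$ and
$$\Phi(t_{j+1})-\Phi(t_j)\ge N(t_j)^{-1}\ge(t_j-t_{j+1})/T.$$
Since $\Phi$ and $N$ are locally bounded, $t_j\to-\infty$. Choose $j$ with $t_{j+1}<s\le t_j$. Then $t_j-s\le T$, and $|x(s)-x(t_j)|\ls1$ by \eqref{const}. As $|\Phi-x|\le A$, the corollary follows with $c_1=1/T$.
\end{proof}

\section{Finite mass}

Let $\Omega_\rho(t)=\{z:|x-x(t)|\ge\rho\}$ for $\rho\ge0$.

\begin{lemma}\label{tail}
Uniformly in $t$, we have $\int_{\Omega_\rho(t)}|u(t)|^5\ls\lb\rho\rb^{-7/10}$. In particular $u^5\in L^\infty_tL^1_{xy}$.
\end{lemma}

\begin{proof}
Let $b_K(\rho)$ be the supremum over $t$ of $b_K(\Omega_\rho(t))$, and define $\tilde a_K(\rho)$ and $\tilde b_K(\rho)$ in the same way. By \eqref{K1}, \eqref{source}, and \eqref{duhamel},
\begin{equation}\label{rec0}
b_K(0)\ls\tilde a_K(0)\tilde b_K(0).
\end{equation}
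Now let $\rho\ge4C_1$. At points with $x\ge x(t)+\rho$ we use the second formula in \eqref{duhamel}, and at points with $x\le x(t)-\rho$ the first one. In both cases \eqref{ballistic} shows that the sources at time $t'$ outside of $\Omega_{\rho/2}(t')$ satisfy $|x-x'|\ge\rho/4$. Using \eqref{K2} for $|s|\le\rho/(4C_*K^2)$ and \eqref{K1} otherwise, we find
$$\int_\R\sup_{|z|\ge\rho/4}|G_K(s,z)|\,ds\ls K\lb K\rho\rb^{-1/3}.$$
Consequently
\begin{equation}\label{rec1}
b_K(\rho)\ls\tilde a_K(\rho/2)\tilde b_K(\rho/2)+\lb K\rho\rb^{-1/3}\tilde a_K(0)\tilde b_K(0).
\end{equation}

Let $\e>0$. By compactness and $N\ge1$, there are $\rho_0\ge4C_1$ and $K_0\le\min(1,1/\rho_0)$ such that $\tilde a_K(\rho_0/2)\le\e$ for all $K$, and $\tilde a_K(0)\le\e$ for $K\le K_0$. For $\kappa>0$ put
$$\omega(K,\rho)=\kappa+k^{2/5}\lb k\rho\rb^{-1/3},\qquad k=\min(1,K).$$
Then $\beta=\sup_{K,\rho}b_K(\rho)/\omega(K,\rho)$ is finite, and $\tilde b_K(\rho)\le\beta\omega(K,\rho)$. We claim that
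$$\beta\le C\e\beta+C(K_0,\rho_0).$$
For $\rho\ge\rho_0$ the required bound follows from \eqref{rec1}, where we use $\tilde a_K(0)\tilde b_K(0)\ls1$ if $K>K_0$. For $\rho\le\rho_0$ and $K\le K_0$ it follows from \eqref{rec0}. In the remaining case $\omega$ is bounded below in terms of $K_0$ and $\rho_0$, while $b_K\ls1$.

We fix $\e$ small and let $\kappa\to0$. This gives $b_K(\rho)\ls k^{2/5}\lb k\rho\rb^{-1/3}$, and therefore
$$\|P_Ku(t)\|_{L^5(\Omega_\rho(t))}^5\ls K^{-1/2}b_K(\rho)^3\ls K^{-1/2}k^{6/5}\lb k\rho\rb^{-1}.$$
Summing the fifth roots over $K$ proves the lemma.
\end{proof}

\begin{prop}\label{mass}
We have $N(t)\sim1$, and the set $\{u(t,\cdot+z(t)):t\in\R\}$ is precompact in $H^1$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{lowfreq}
\|P_Ku(t)\|_2\ls K\qquad\text{for small }K.
\end{equation}
On the half-space $\{x\ge x(t)\}$ we use the second formula in \eqref{duhamel}, where we may now replace $f_K$ by $u^5$. Split $u^5(t+s)=F^{out}(s)+F^{in}(s)$, where $F^{out}(s)$ is the restriction to $\Omega_{c_1s/2}(t+s)$. By Lemma \ref{tail}, $\|F^{out}(s)\|_1\ls\lb s\rb^{-7/10}$, which is square integrable. Expanding the square and using \eqref{K1}, we get
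$$\Big\|\int_0^\infty G_K(-s)*F^{out}(s)\,ds\Big\|_2^2\ls\iint\frac{K^5\|F^{out}(s)\|_1\|F^{out}(s')\|_1}{\lb K^3(s-s')\rb^{4/3}}\,ds\,ds'\ls K^2.$$
For $s\ge4C_1/c_1$, \eqref{ballistic} shows that the support of $F^{in}(s)$ has distance at least $c_1s/4$ from the half-space. If $4C_*K^2\le c_1$, then \eqref{K2} applies. For smaller $s$ we use $\|G_K(s)\|_2\ls K^{5/2}$. So $F^{in}$ contributes at most
$$C\int_0^\infty K^{5/2}\lb Ks\rb^{-2}ds\ls K^{3/2}.$$
The half-space $\{x\le x(t)\}$ is treated in the same way, with the first formula in \eqref{duhamel}. This proves \eqref{lowfreq}.

Thus the mass is finite, positive, and conserved. Suppose that $N(t_n)\to\infty$. By compactness, $\|P_{>K}u(t_n)\|_2\to0$ for every $K$, and then \eqref{lowfreq} shows that the mass is zero. Hence $N\sim1$, and the translated orbit is precompact in $\dot H^1$. By \eqref{lowfreq} it is also precompact in $L^2$.
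\end{proof}

\section{The transversal virial estimate}

\subsection{A convex weight for an arbitrary path}

\begin{lemma}\label{weight}
Let $p_1,\dots,p_T\in\R^2$ and $\ell>0$. There is a function $\varphi\in C^\infty(\R^2)$ with
$$|\nabla\varphi|\le\ell\sqrt T,\qquad0\le D^2\varphi\le I,\qquad\ell|D^3\varphi|+\ell^2|D^4\varphi|\le C,$$
and $\Delta\varphi(p_i)\ge c$ for all $i$. Here $c$ and $C$ are positive absolute constants.
\end{lemma}

\begin{proof}
By scaling we take $\ell=1$. Let $B$ be the closed disc of radius $\sqrt T$ about the origin. For $m_i\in\R^2$ and $h_i\in\R$ put $\psi(q)=\max_i(m_i\cdot q+h_i)$, and consider
$$\mathcal G(m,h)=\int_B\psi\,dq-\pi\sum_ih_i+\frac\pi2\sum_i|m_i-p_i|^2.$$
Since $|B|=\pi T$, adding a constant to all $h_i$ does not change $\mathcal G$. If $\max h_i=0$, then $\int_B\psi\ge0$. So $\mathcal G$ is coercive on this set and has a minimizer, which we fix. Let
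$$B_i=\{q\in B:\psi(q)=m_i\cdot q+h_i\},\qquad q_i=p_i-m_i.$$
Each $B_i$ is compact and convex. Let $l$ be an affine function, and add $\e l$ to the $i$-th affine piece of $\psi$. Minimality and dominated convergence give, as $\e\downarrow0$,
$$\pi\,l(q_i)\le\int_{B_i}l_+\,dq.$$
The choice $l=1$ shows that $|B_i|\ge\pi$. If $q_i$ were not in $B_i$, a separating $l$ would violate the inequality. Thus $q_i\in B_i$. Because of its area, $B_i$ contains a segment from $q_i$ to $q_i+e_i$ with $|e_i|=1$.

Now define
$$\varphi_0(y)=\max_{q\in B}\Big(y\cdot q-\frac12|q|^2-\psi(q)\Big).$$
This function is convex, with Lipschitz constant $\sqrt T$. The function $\frac12|y|^2-\varphi_0(y)=\min_{q\in B}(\frac12|y-q|^2+\psi(q))$ is convex as well. So $\varphi_0\in C^{1,1}$ and $0\le D^2\varphi_0\le I$.

Let $q\in B_i$ and $y=m_i+q$. For all $q'\in B$,
$$y\cdot q'-\frac12|q'|^2-\psi(q')\le q\cdot q'-\frac12|q'|^2-h_i\le\frac12|q|^2-h_i,$$
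with equality at $q'=q$. Hence $\nabla\varphi_0(m_i+q)=q$. In particular $\pd_{e_i}\varphi_0$ increases by $1$ along the segment from $p_i$ to $p_i+e_i$. Since $\nabla\varphi_0$ is $1$-Lipschitz, $\pd_{e_i}\varphi_0$ increases by at least $\frac12$ along each translate of this segment by a vector of length at most $\frac14$. Therefore
$$\int_{|y-p_i|\le2}\Delta\varphi_0\,dy\ge\frac14.$$
We take $\varphi=\varphi_0*\vartheta$, where $\vartheta\in C_c^\infty$ is a fixed probability density that is positive on $\{|y|\le2\}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Let $T$ be a large integer, and let $\ell,R\ge1$. Take $\varphi$ from Lemma \ref{weight} with $p_i=y(i)$. The operators
$$Z=\nabla\varphi(y)\cdot\nabla_y+\tfrac12\Delta\varphi(y),\qquad J_R=\pd_x^{-1}(1-\Pi_R)$$
are skew symmetric and commute. We consider
$$V(t)=\lb J_Ru(t),Zu(t)\rb.$$
The symbols of $R^{-1}J_R$ and $\Pi_R$ are bounded, and they tend to zero almost everywhere as $R\to\infty$. So by Proposition \ref{mass},
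$$\e_1(R):=\sup_t\big(R^{-1}\|J_Ru(t)\|_2+\|\nabla\Pi_Ru(t)\|_2\big)\to0\qquad(R\to\infty).$$
In particular
\begin{equation}\label{Vbound}
|V(t)|\ls\e_1(R)R\,\ell\sqrt T.
\end{equation}

For $H^4$-solutions we have $V'=-2\lb(1-\Pi_R)(\Delta u+u^5),Zu\rb$. The term with $\pd_x^2$ vanishes, because $\pd_x$ and $\Pi_R$ commute with $Z$. Integration by parts in $y$ gives
\begin{equation}\label{virial}
\begin{split}
V'={}&2\int\varphi_{jk}\,\pd_ju\,(1-\Pi_R)\pd_ku-\frac23\int\Delta\varphi\,u^6\\
&-\frac12\int\Delta^2\varphi\,u\,(1-\Pi_R)u+2\lb u^5,Z\Pi_Ru\rb,
\end{split}
\end{equation}
where $j$ and $k$ are summed over the two $y$-variables. By Proposition \ref{local}(3) and \eqref{refined}, the integrated form of \eqref{virial} holds for our solution.

\emph{The main terms.} Let $t\in[i-1,i]$. We diagonalize $D^2\varphi(p_i)$ and apply \eqref{gap} to its eigenvectors. By compactness, $\|\pd_eu(t)\|_2$ is bounded below uniformly in $t$ and in the unit vector $e$. Hence
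$$2\varphi_{jk}(p_i)\int\pd_ju\,\pd_ku-\frac23\Delta\varphi(p_i)\int u^6\gs\Delta\varphi(p_i)\gs1.$$
Moreover $|D^2\varphi(y)-D^2\varphi(p_i)|\ls\min(1,|y-p_i|/\ell)$, and $|y(t)-p_i|\ls1$ by \eqref{const}. By Proposition \ref{mass}, freezing the coefficients at $p_i$ causes an error that tends to zero as $\ell\to\infty$, uniformly in $t$ and $T$. The third term in \eqref{virial} is $O(\ell^{-2})$. The first three terms together are therefore at least
$$c_2-\e_2(\ell)-C\e_1(R).$$
Here $c_2>0$ does not depend on $\ell$, $R$, or $T$, and $\e_2(\ell)\to0$ as $\ell\to\infty$.

\emph{The truncation error.} By \eqref{duhamel}, the second bound in \eqref{K1}, \eqref{source}, and Lemma \ref{tail},
$$\|\Pi_RP_Ku(t)\|_\infty\ls R^{-1}\min(1,K^{-1/2}).$$
Summation over $K$ yields
$$\|\nabla\Pi_RP_{\le1}u\|_\infty+\|\Pi_RP_{>1}u\|_\infty\ls R^{-1}.$$
Bernstein's inequality gives $\|\Pi_RP_{\le1}u\|_\infty\ls R^{-1/2}$. For the part $P_{>1}u$ we move $Z$ onto $u^5$. This leads to
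$$|\lb u^5,Z\Pi_Ru\rb|\ls R^{-1}\ell\sqrt T\,\big(\|u^5\|_1+\|\nabla u^5\|_1\big)+R^{-1/2}.$$
Now $\|\nabla u^5\|_1\ls\|u\|_{16/3}^4\|\nabla u\|_4\ls\|\nabla u\|_4$, and $\int_0^T\|\nabla u\|_4\,dt\ls T$ by Proposition \ref{critical}. Thus
$$\int_0^T|\lb u^5,Z\Pi_Ru\rb|\,dt\ls T\big(R^{-1}\ell\sqrt T+R^{-1/2}\big).$$

\emph{Conclusion.} We put $R=\Lambda\sqrt T$, integrate \eqref{virial} over $[0,T]$, and divide by $T$. With \eqref{Vbound} we arrive at
$$c_2\le\e_2(\ell)+C\frac\ell\Lambda+C(1+\ell\Lambda)\,\e_1(R)+CR^{-1/2}.$$
We choose first $\ell$ and then $\Lambda$ so large that the first two terms on the right add up to less than $c_2/2$. The other two tend to zero as $T\to\infty$, which is a contradiction.

Hence $E_c=E(W)$. So the $Y$-norm of a solution with data in $\Rr$ is bounded in terms of its energy. Part (1) of Theorem \ref{main} now follows from Proposition \ref{local}. \qed

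\end{document}
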